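\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\hB}{\widehat{B}}
\newcommand{\hotimes}{\mathbin{\widehat{\otimes}}}
\newcommand{\sm}{\mathrm{sm}}

\begin{document}

\title{Deformation rings of surfaces and a converse to Murphy's law}
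\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the versal deformation ring of a smooth projective surface, in any characteristic, is algebraic and has a singularity type of finite type over $\bZ$, with the possible exception of some surfaces of Kodaira dimension one with wild fibers. The same holds for the deformation ring of every genus one fibration, wild or not. The versal formal deformations need not be effective. This answers a question of Vakil for these objects.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field $k$. Put $W=k$ in characteristic zero, and let $W$ be the ring of Witt vectors of $k$ otherwise. The infinitesimal deformations of $X$ are all induced from one formal deformation over a complete local $W$-algebra $R_X$, the hull of Schlessinger~\cite{Sch}. The construction of the hull presents it by formal power series, and one would like to know which power series can occur.

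Call a complete local $W$-algebra $R$ \emph{algebraic} if it is the completion of a $W$-algebra of finite type at a $k$-point. Say that $R$ is \emph{defined over $\bZ$} if, for some $r$ and some finitely generated ring $S$, the $W$-algebra $R[[x_1,\dots,x_r]]$ is the completion of $S\otimes_{\bZ}W$ at a $k$-point. The second condition implies the first (Lemma~\ref{lem:variables}).

Vakil's ``Murphy's law'' asserts that every singularity type of finite type over $\bZ$ appears in the deformation space of a smooth projective surface~\cite{Vak}. In the introduction to that paper he asks whether anything else can appear. Specifically, he asks for a projective manifold, or any other non-pathological object, whose deformation space is not equivalent to one of finite type over $\bZ$.

When the versal formal deformation is \emph{effective}, that is, comes from a family over $\Spec R_X$, Artin's algebraization theorem~\cite{Art1} applies. This happens if $H^2(X,\cO_X)=0$, and also for minimal surfaces of general type~\cite{Art2}. Effectivity fails for K3 surfaces and abelian surfaces, but their hulls are power series rings. Surfaces of Kodaira dimension one fall under neither argument. They can have non-algebraic deformations, obtained by regluing the fibration with translations~\cite{Kod}. They can also be obstructed~\cite{Kas}, and in positive characteristic they may fail to lift to characteristic zero~\cite{Par}. Our main result includes most of these surfaces. We write $q$ for the dimension of the Picard scheme.

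\begin{theorem*}
Let $X$ be a smooth projective surface over an algebraically closed field. If $X$ has Kodaira dimension one, assume either that the genus one fibration of its minimal model has no wild fiber, or that $\chi(\cO_X)=1-q$. Then $R_X$ is algebraic and is defined over $\bZ$.
\end{theorem*}

\noindent This is Proposition~\ref{prop:main}. Together with Vakil's theorem, it shows that the singularity types of the deformation spaces of these surfaces are exactly those of finite type over $\bZ$. The theorem covers, for example, all surfaces with $H^1(X,\cO_X)=0$. Our main interest is in characteristic $p$, where the statement concerns the full deformation ring over the Witt vectors. Quasi-elliptic surfaces are allowed, and so are tame multiple fibers of multiplicity divisible by $p$.

The theorem does not settle Vakil's question in general. For the surfaces that it omits, we prove the corresponding statement for the deformations of the fibration $X\to C$ (Corollary~\ref{cor:fibration}), but not for those of $X$ alone. In higher dimensions we treat only certain varieties fibered in abelian varieties over a curve (Corollary~\ref{cor:higher}).

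The proof rests on the observation that Artin's argument, in the form given to it by Conrad and de Jong~\cite{CdJ}, needs less than effectivity. It is enough to have finitely presented data over the hull from which a formal deformation can be assembled \emph{without further obstructions}. For a genus one fibration these data are the base curve, the Jacobian away from the bad fibers, and the surface itself over an \'etale neighborhood of the bad fibers. What remains is to lift a torsor and to glue it along an affine curve. This step is where effectivity is lost, but it is unobstructed.

The closest earlier work known to us is that of Partsch~\cite{Par}, who used the unobstructedness of torsors to compare the deformations of a smooth elliptic fiber bundle with those of its Jacobian. In the presence of multiple or reducible fibers a surface is no longer a torsor under its Jacobian, and we handle those fibers by approximation. Lemma~\ref{lem:picard} adapts an argument used for Enriques surfaces in~\cite{EHS,Lie}.

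\subsection{Summary of the paper}

Section~\ref{sec:hulls} gives the criterion for a hull to be algebraic and explains how to pass from finitely generated fields to $\bZ$. Section~\ref{sec:jac} recalls what we need about Jacobians. The main argument is in Section~\ref{sec:fib}, which treats deformations of fibrations. We deduce the theorem in Section~\ref{sec:surf}. Section~\ref{sec:ex} contains examples and describes the case left open.

\subsection{Notational conventions}

Throughout, $\Lambda$ is a noetherian local ring. Artinian and complete local $\Lambda$-algebras are assumed to be noetherian, with the same residue field as $\Lambda$. If $R$ is such an algebra, $\fm_R$ or $\fm$ is its maximal ideal and $R_n=R/\fm^{n+1}$. A subscript $n$ on a scheme over $R$ indicates base change to $R_n$. We call $R$ \emph{algebraic} if it is the completion of a $\Lambda$-algebra of finite type at a maximal ideal. The letters $k$ and $W$ keep the meaning given above, and $k_0$ denotes a field that need not be algebraically closed. Varieties are geometrically integral.

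A \emph{deformation problem} is one of the following homogeneous groupoids, in the sense of~\cite{Rim}. The first is $\Def(X)$, for a smooth projective variety $X$. The second is $\Def(f)$, for a morphism $f:X\to C$ of smooth projective varieties, where $X$, $C$ and $f$ all vary. Each has a finite dimensional tangent space $T^1$ and obstruction space $T^2$. These are the cohomology groups of $R\Gamma(X,T_X)$ in the first case, and of the fiber of
\[
R\Gamma(X,T_X)\oplus R\Gamma(C,T_C)\to R\Gamma(X,f^*T_C)
\]
in the second. The spaces commute with extension of the residue field, and obstruction classes are functorial for maps of small extensions, including maps that enlarge the residue field.

A \emph{hull} is a complete local $\Lambda$-algebra $R$ with a versal formal object $\xi=(\xi_n)$ that is bijective on tangent spaces. Over $W$ we denote the hulls by $R_X$ and $R_f$. Any versal ring is a power series ring over the hull.

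\section{Hulls} \label{sec:hulls}

\subsection{A criterion for algebraicity}

\begin{lemma} \label{lem:variables}
If $R[[x]]$ is algebraic then so is $R$.
\end{lemma}
\begin{proof}
Write $R[[x]]$ as the completion of an algebra $S$ of finite type. Choose $y\in S$ congruent to $x$ modulo the square of the maximal ideal. By Weierstrass division, $R\to R[[x]]/(y)$ is an isomorphism, and the target is a completion of $S/(y)$.
\end{proof}

\begin{proposition} \label{prop:criterion}
Assume that $\Lambda$ is excellent, and let $(R,\xi)$ be a hull. Suppose there are a $\Lambda$-algebra $S$ of finite type and a homomorphism $u:S\to R$ with the following property.
\begin{itemize}
\item[$(*)$] Let $R'$ be a complete local $\Lambda$-algebra, $\iota:R_1\to R'_1$ an isomorphism, and $u':S\to R'$ a homomorphism that agrees with $\iota u$ modulo $\fm_{R'}^2$. Then $\iota_*\xi_1$ extends to a formal object over $R'$.
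\end{itemize}
Then $R$ is algebraic.
\end{proposition}
\begin{proof}
We apply the approximation theorem of \cite{CdJ}, in the form \cite[Tag 07XB]{SP}, to the functor $\Hom_\Lambda(S,-)$. It provides an \emph{algebraic} $R'$, with $\iota$ and $u'$ as in $(*)$, such that the associated graded rings of $R$ and $R'$ are isomorphic. Let $\xi'$ be a formal object over $R'$ extending $\iota_*\xi_1$. By versality, $\xi'$ is induced by a homomorphism $R\to R'$ lifting $\iota$. This homomorphism is surjective because it is surjective modulo $\fm^2$. Since $R_n$ and $R'_n$ have the same length for every $n$, it is an isomorphism.
\end{proof}

\begin{corollary}[Artin] \label{cor:effective}
Assume that $\Lambda$ is excellent. If the versal formal deformation of $X$ is induced by a smooth proper algebraic space over the hull, then the hull is algebraic.
\end{corollary}
\begin{proof}
The algebraic space descends to a smooth proper one over a subalgebra $S$ of finite type. Its pullback by $u'$ gives the formal object required in $(*)$. Here, and again below, we use that a nilpotent thickening of a scheme in the category of algebraic spaces is a scheme.
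\end{proof}

\subsection{Change of coefficients}

\begin{lemma} \label{lem:basechange}
Let $\Lambda\to\Lambda'$ be a local homomorphism of noetherian local rings, and let $R$ be the hull of a deformation problem over $\Lambda$. Then $R\hotimes_\Lambda\Lambda'$ is the hull, over $\Lambda'$, of the problem obtained by extending the residue field.
\end{lemma}
\begin{proof}
We recall a standard description of hulls by obstructions (cf.~\cite{FM}). Let $\xi$ be any formal object over a ring $R$ that is bijective on tangent spaces. Write $R=P/I$, where $P=\widehat\Lambda[[x_1,\dots,x_d]]$ and $I\subset\fm_P^2+\fm_\Lambda P$. By the Artin--Rees lemma, for large $N$ the kernel of
\[
P/(\fm_PI+\fm_P^N)\to P/(I+\fm_P^N)
\]
is $I/\fm_PI$. The obstruction to extending $\xi$ is therefore a linear map
\[
o:(T^2)^\vee\to I/\fm_PI,
\]
independent of $N$. We claim that $\xi$ is versal if and only if $o$ is surjective.

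If $o$ is not surjective then $\xi$ extends from $P/(I+\fm_P^N)$ to a quotient $A$ of $P/\fm_P^N$ of greater length. Versality would give a compatible homomorphism $R\to A$. It would be surjective, because the relative cotangent spaces agree, and it would factor through $R/\fm_R^N$. This is impossible for reasons of length.

Conversely, assume that $o$ is surjective. Let $A'\to A$ be a small extension, and let $\varphi:R\to A$ be a homomorphism such that $\varphi_*\xi$ has a lift $\eta$ to $A'$. Lift $\varphi$ to $P\to A'$. The composite of $o$ with the induced map $I/\fm_PI\to\ker(A'\to A)$ is the obstruction to lifting $\varphi_*\xi$, so it is zero. Thus $P\to A'$ factors through $R$. The isomorphism classes of lifts of $\varphi_*\xi$ are permuted transitively by $T^1\otimes\ker(A'\to A)$, so we may change $R\to A'$ by a derivation to make it induce $\eta$. This proves the claim.

Now $R\hotimes_\Lambda\Lambda'=P'/IP'$, with $P'=\widehat{\Lambda'}[[x_1,\dots,x_d]]$. Its tangent map is obtained from that of $R$ by extension of scalars. Its obstruction map is obtained by extending scalars in $o$ and composing with the natural surjection onto $IP'/\fm_{P'}IP'$. Both conditions are therefore preserved.
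\end{proof}

\begin{proposition} \label{prop:Z}
Consider a deformation problem for a variety or morphism defined over a finitely generated subfield $k_0$ of $k$. Suppose that its hull is algebraic over every excellent local ring with residue field $k_0$. Then the hull over $W$ of its extension to $k$ is defined over $\bZ$.
\end{proposition}
\begin{proof}
Choose a homomorphism from $T=\bZ[t_1,\dots,t_r]$ to $k_0$ whose image generates $k_0$ as a field. Let $\Lambda$ be the localization of $T$ at the kernel, and let $\Lambda'\simeq W[[x_1,\dots,x_r]]$ be the completion of $T\otimes_\bZ W$ at the resulting $k$-point. Let $R_\Lambda$ be the hull over $\Lambda$, and let $R$ be the hull over $W$. Applying Lemma~\ref{lem:basechange} to $\Lambda\to\Lambda'$ and to $W\to\Lambda'$, and using the uniqueness of hulls, we get
\[
R_\Lambda\hotimes_\Lambda\Lambda'\simeq R[[x_1,\dots,x_r]].
\]
By hypothesis, $R_\Lambda$ is a completion of $S\otimes_T\Lambda$ for a finitely generated $T$-algebra $S$. The left side is then the completion of $S\otimes_T(T\otimes_\bZ W)=S\otimes_\bZ W$ at a $k$-point.
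\end{proof}

\section{Jacobians} \label{sec:jac}

\begin{definition}
A \emph{good family} over a scheme $S$ is a flat proper algebraic space $Y\to S$ of finite presentation such that either
\begin{enumerate}[label=(\alph*)]
\item all geometric fibers are integral curves of arithmetic genus one, or
\item all geometric fibers admit the structure of an abelian variety.
\end{enumerate}
It is \emph{pointed} if it is equipped with a section $e$ of the smooth locus $Y^{\sm}$.
\end{definition}

We use the following facts. See \cite[II.2.7]{DR} and \cite[IV, 12.2]{EGA} for case (a), and \cite[Chapter~6]{GIT} for case (b).

For a flat projective morphism of noetherian schemes, goodness of either type is an open condition on the base. A good family $Y$ carries an action of a smooth commutative group $G(Y)$ of \emph{translations}, under which $Y^{\sm}$ is a torsor. The group and the action are functorial for isomorphisms and commute with base change. In case (a) the group is $\Pic^0_{Y/S}$. In case (b) it is an abelian scheme, equal to $Y$ if $Y$ is pointed.

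A pointed family of type (a) has the line bundle $M=\cO(3e)$. A pointed family of type (b) with a polarization $\lambda$ has the line bundle $M=(1,\lambda)^*\mathcal P^{\otimes3}$, where $\mathcal P$ is the normalized Poincar\'e bundle. In both cases $M$ is relatively very ample, and its direct image is locally free and commutes with base change.

The \emph{Jacobian} of a good family is the quotient
\[
J(Y)=(Y\times_SY^{\sm})/G(Y)
\]
by the diagonal action. It is pointed by the image of the diagonal of $Y^{\sm}$. A section $y_0$ of $Y^{\sm}$ gives a pointed isomorphism
\begin{equation} \label{eqn:jac}
Y\to J(Y),\qquad y\mapsto[y,y_0],
\end{equation}
so $J(Y)$ is a good family of the same type as $Y$. In case (b), a relatively ample line bundle on $Y$ determines a polarization of $J(Y)$.

Let $J$ be a pointed good family. A \emph{$J$-form} is a good family $Y$ of the same type with a pointed isomorphism $J(Y)\simeq J$.

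\begin{lemma} \label{lem:forms}
Put $G=G(J)$. The functor $P\mapsto J\times^GP$ is an equivalence from $G$-torsors to $J$-forms.
\end{lemma}
\begin{proof}
The $J$-forms make up a stack in the \'etale topology. By~\eqref{eqn:jac}, each of them is locally isomorphic to $J$. It remains to identify the automorphisms of $J$ as a $J$-form. Translations induce the identity on the Jacobian, by its definition. Any automorphism is the composite of a translation and an automorphism $\varphi$ fixing $e$, and~\eqref{eqn:jac} identifies $J(\varphi)$ with $\varphi$. Hence the automorphism group is $G$.
\end{proof}

\begin{lemma}[cf.\ {\cite[Section~4]{Par}}] \label{lem:lift}
Let $S_0\subset S$ be a nilpotent thickening of affine schemes, and let $J$ be a pointed good family over $S$. Every $J$-form over $S_0$ extends to $S$. Every isomorphism over $S_0$ between two $J$-forms over $S$ extends to $S$.
\end{lemma}
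\begin{proof}
We may assume that the ideal $I$ of $S_0$ has square zero. Since $G=G(J)$ is smooth, there is an exact sequence
\[
0\to\Lie(G_{S_0})\otimes I\to G\to G_{S_0}\to0
\]
on the common small \'etale site of $S_0$ and $S$. The first term is quasi-coherent, so it has no higher cohomology. Thus $G(S)\to G(S_0)$ is surjective and $H^1(S,G)\to H^1(S_0,G_{S_0})$ is bijective. The isomorphisms between two $G$-torsors form a $G$-torsor, so both assertions follow from Lemma~\ref{lem:forms}.
\end{proof}

\section{Fibrations} \label{sec:fib}

\begin{proposition} \label{prop:fibration}
Let $\Lambda$ be an excellent local ring with residue field $k_0$. Let $f:X\to C$ be a flat morphism from a smooth projective variety to a smooth projective curve over $k_0$. Assume that
\begin{enumerate}[label=(\roman*)]
\item $f$ is a good family over a neighborhood of a point $c\in C(k_0)$, and
\item $H^0(C,R^2f_*\cO_X)=0$.
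\end{enumerate}
Then the hull of $\Def(f)$ is algebraic.
\end{proposition}

The second condition is automatic when $X$ is a surface. Nothing is assumed about the fibers that are not good. The proof occupies the rest of this section.

Let $R$ be the hull, with formal object $\xi=(f_n:X_n\to C_n)$. The morphisms $f_n$ are flat, by the fiberwise criterion. We repeatedly use Grothendieck's existence theorem \cite[III, 5.1.4, 5.1.8, 5.4.5]{EGA} for coherent sheaves, for closed subschemes, and for formal schemes with an ample line bundle.

Since $H^2(C,\cO_C)=0$, the $C_n$ are the reductions of a smooth projective curve $\cC$ over $R$. Lift $c$ to a section of $\cC$. Its complement is an affine scheme $U=\Spec B$. Let $\hB$ be the $\fm$-adic completion of $B$.

\subsection{The bad fibers}

Fix an ample line bundle $N$ on $X$, and an affine open neighborhood $C^\circ$ of $c$ over which $f$ is good.

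\begin{lemma} \label{lem:ample}
Each of the restrictions of $N$ to $f^{-1}(U_0)$ and to $f^{-1}(C^\circ)$ extends to a compatible system of line bundles on the corresponding open subschemes of the $X_n$.
\end{lemma}
\begin{proof}
Suppose that both have been extended to $X_n$. The obstructions to extending them to $X_{n+1}$ are sections of $R^2f_*\cO_X\otimes\fm^{n+1}/\fm^{n+2}$ over the affine schemes $U_0$ and $C^\circ$. In case (a) this sheaf is zero.

In case (b), the difference of the two sections over $U_0\cap C^\circ$ is the obstruction to extending a line bundle that is trivial modulo $\fm$. \'Etale locally on the base, such a line bundle is a section of the dual abelian scheme. That scheme is smooth, so the difference vanishes. The two obstructions therefore glue to a section over $C$, which is zero by (ii).
\end{proof}

It follows that the schemes $X_n|_{U_n}$ are the reductions of a projective $\hB$-scheme $Y$. It is flat over $\hB$, by the local criterion for flatness at its closed points.

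The set of points of $\Spec\hB$ over which $Y$ is not good, of the same type as $f$, is closed. It does not contain the generic point of $U_0$. It therefore lies in the zero set of an element $\delta\in\hB$ with nonzero image in $B/\fm B$. After replacing $\delta$ by a multiple, we may assume that it also vanishes on the nonempty finite set $C\smallsetminus C^\circ$.

The ring $\hB/\delta\hB$ is $\fm$-adically complete and has finite length modulo $\fm$, so it is finite over $R$. By Nakayama's lemma it is a quotient $B/\mathfrak a$ of $B$. Since $B/\mathfrak a$ is already complete, we have $\mathfrak a\hB=\delta\hB$. The subscheme $\Spec B/\mathfrak a$ of $U$ is finite over $R$, hence closed in $\cC$. Let $V$ be its complement in $\cC$. Then
\[
V\times_\cC\Spec\hB=\Spec\hB[1/\delta],
\]
and $V_0$ is an affine neighborhood of $c$ contained in $C^\circ$. In particular, $U_0$ and $V_0$ cover $C$.

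\subsection{Algebraization of the Jacobian}

We have pointed good families
\[
J^\flat=J\bigl(Y\otimes_{\hB}\hB[1/\delta]\bigr)
\qquad\text{and}\qquad
J_n=J(X_n|_{V_n}).
\]
The reduction of $\Spec\hB[1/\delta]$ modulo $\fm^{n+1}$ is $U_n\cap V_n$, and $J^\flat$ and $J_n$ are canonically identified there.

\begin{lemma} \label{lem:jacobian}
There is a pointed good family $J$ over $V$ whose pullbacks to $\Spec\hB[1/\delta]$ and to the $V_n$ are $J^\flat$ and the $J_n$, compatibly with these identifications.
\end{lemma}
\begin{proof}
In case (b), the line bundles of Lemma~\ref{lem:ample} give polarizations of $J^\flat$ and of the $J_n$. They agree over $U_n\cap V_n$, by the rigidity of homomorphisms of abelian schemes, since they agree modulo $\fm$. In both cases, then, the line bundles $M$ of Section~\ref{sec:jac} give compatible embeddings $J^\flat\subset\bP(E^\flat)$ and $J_n\subset\bP(E_n)$, where $E^\flat$ and $E_n$ are their direct images.

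Choose a finite $\hB$-module $E$ with $E[1/\delta]=E^\flat$. Let $\bar e\subset\bar J\subset\bP(E)$ be the scheme-theoretic closures of the section of $J^\flat$ and of $J^\flat$ itself. Reduce $E$, $\bar e$ and $\bar J$ modulo $\fm^{n+1}$, and glue them over $U_n\cap V_n$ to $E_n$, the section of $J_n$, and $J_n$. This gives a coherent sheaf on $C_n$ with two closed subschemes of its projectivization, compatibly as $n$ varies.

By the existence theorem these come from a coherent sheaf $\cE$ on $\cC$ and closed subschemes $e\subset\mathcal J\subset\bP(\cE)$. Their pullbacks to $\hB$ are $E$, $\bar e$ and $\bar J$, because finite $\hB$-modules and closed subschemes of projective $\hB$-schemes are determined by their reductions. Hence $J=\mathcal J|_V$ has the required pullbacks.

It remains to check that $(J,e)$ is a pointed good family over the local ring of each point $v\in V$. Since $\cC$ is proper over $R$, the point $v$ specializes to a point of $U_0$ or to $c$. In the first case, going-down shows that $v$ is in the image of the flat morphism $\Spec\hB[1/\delta]\to V$, and the assertion follows by flat descent.

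In the second case it suffices to work over $\cO_{\cC,c}$. There $J$ is flat, because it is proper and all the $J_n$ are flat. It is good because its closed fiber is. The scheme $e$ is finite over $\Spec\cO_{\cC,c}$, being proper with finite closed fiber, and it maps isomorphically modulo every power of $\fm$. It is therefore a section. It lies in the smooth locus because its closed point does.
\end{proof}

Thus $Y$ is a $J$-form over $\hB[1/\delta]$, the scheme $X_1|_{V_1}$ is a $J$-form over $V_1$, and the two structures agree over $U_1\cap V_1$.

\subsection{Approximation}

\begin{lemma} \label{lem:approx}
There are an \'etale $B$-algebra $B^+$ with $B^+/\fm^2B^+=B/\fm^2B$, a flat projective $B^+$-scheme $Y^+$, and a structure of $J$-form on its restriction to $V\times_\cC\Spec B^+$, whose reduction modulo $\fm^2$ is $X_1|_{U_1}$ with its structure of $J$-form over $U_1\cap V_1$.
\end{lemma}
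\begin{proof}
The ring $B$ is of finite type over a complete local ring, so $B\to\hB$ is regular. By Popescu's theorem \cite[Tag 07GC]{SP}, $\hB$ is a filtered colimit of smooth $B$-algebras. By Lemma~\ref{lem:forms}, the structure of $J$-form on $Y$ consists of a $G(J)$-torsor $P$ and an isomorphism with $J\times^{G(J)}P$. These data are of finite presentation. Hence $Y$ and its structure of $J$-form descend to a smooth $B$-algebra $B'$ mapping to $\hB$.

A section of a smooth algebra modulo an ideal lifts after an \'etale extension that is trivial modulo that ideal \cite[Tag 07M7]{SP}. Therefore $B'\to\hB\to B/\fm^2B$ lifts to a homomorphism of $B$-algebras $B'\to B^+$, with $B^+$ as in the statement. We obtain $Y^+$ by pulling back along this homomorphism.
\end{proof}

\subsection{Regluing}

\begin{proof}[Proof of Proposition~\ref{prop:fibration}]
We have constructed the following objects, all of finite presentation over $R$:
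\begin{enumerate}
\item a smooth proper curve $\cC$, an open subscheme $V$, and an \'etale morphism $\Spec B^+\to\cC$;
\item a pointed good family $J$ over $V$;
\item a flat proper $B^+$-scheme $Y^+$, with a structure of $J$-form over the preimage of $V$.
\end{enumerate}
They descend, with these properties, to a $\Lambda$-subalgebra $S\subset R$ of finite type. We verify condition $(*)$ of Proposition~\ref{prop:criterion}.

Let $R'$, $\iota$ and $u'$ be as in that condition. Base change along $S\to R'_n$ gives
\[
C'_n,\qquad V'_n\subset C'_n,\qquad U'_n\to C'_n,\qquad J'_n\to V'_n,\qquad Y'_n\to U'_n.
\]
For $n=1$, the isomorphism $\iota$ identifies these with $C_1$, $V_1$, $U_1$, $J_1$ and $X_1|_{U_1}$. The morphism $U'_n\to C'_n$ is \'etale and reduces to the open immersion $U_0\to C$, so it is an open immersion. The open subschemes $U'_n$ and $V'_n$ cover $C'_n$. They and their intersection are affine.

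We now construct $J'_n$-forms $Z_n$ over $V'_n$, together with isomorphisms of $J'_n$-forms
\[
\theta_n:Z_n|_{U'_n\cap V'_n}\to Y'_n|_{U'_n\cap V'_n}.
\]
Take $Z_1=X_1|_{V_1}$ and let $\theta_1$ be the identity. Given $(Z_n,\theta_n)$, the first assertion of Lemma~\ref{lem:lift} extends $Z_n$ to $Z_{n+1}$. The second then extends $\theta_n$ to $\theta_{n+1}$.

Gluing $Z_n$ to $Y'_n$ along $\theta_n$ gives flat morphisms $X'_n\to C'_n$, compatible as $n$ varies. For $n=1$ we recover $f_1$. This is a formal deformation of $f$ over $R'$ extending $\iota_*\xi_1$, as required.
\end{proof}

\begin{corollary} \label{cor:fibration}
Let $f:X\to C$ be a flat morphism from a smooth projective variety to a smooth projective curve over $k$. Assume that $f$ is good over a dense open set and that $H^0(C,R^2f_*\cO_X)=0$. Then $R_f$ is defined over $\bZ$. In particular, this holds for every elliptic or quasi-elliptic fibration of a smooth projective surface.
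\end{corollary}
\begin{proof}
Choose a point $c\in C(k)$ in the good locus, and a finitely generated field over which $f$ and $c$ are defined. Apply Propositions~\ref{prop:fibration} and~\ref{prop:Z}.
\end{proof}

\section{Surfaces} \label{sec:surf}

\subsection{Persistence of the fibration}

Let $f:X\to C$ be a flat morphism from a smooth projective variety to a smooth projective curve over $k$, with $f_*\cO_X=\cO_C$. We recall the usual comparison of $\Def(f)$ with $\Def(X)$ (cf.~\cite{Hor}).

Let $A'\to A$ be a small extension with kernel $k$. Suppose we are given a deformation $f_A:X_A\to C_A$ and an extension $X_{A'}$ of $X_A$. Choose an extension $C_{A'}$ of $C_A$. The differences between local extensions of $f_A$ define a class in $H^1(X,f^*T_C)$, which vanishes exactly when $f_A$ extends. By changing $C_{A'}$ we can alter this class by any element of the first group in the exact sequence
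\[
0\to H^1(C,T_C)\to H^1(X,f^*T_C)\to H^0(C,T_C\otimes R^1f_*\cO_X)\to0.
\]
Let $\omega$ be its image in the last group. Then $\Def(f)\to\Def(X)$ is smooth provided that $\omega$ always vanishes. In that case $R_f$ is a power series ring over $R_X$, and $R_X$ is defined over $\bZ$ whenever $R_f$ is.

\begin{corollary} \label{cor:higher}
In the situation of Corollary~\ref{cor:fibration}, assume in addition that $H^0(C,T_C\otimes R^1f_*\cO_X)=0$. Then $R_X$ is defined over $\bZ$. \qed
\end{corollary}

Now let $X$ be a minimal surface of Kodaira dimension one. It has a fibration $f:X\to C$ whose general fiber is an integral curve of arithmetic genus one~\cite{Mum,BM}. A fiber is \emph{wild} if $R^1f_*\cO_X$ has torsion at the corresponding point. If no fiber is wild, then $L=R^1f_*\cO_X$ is a line bundle, $h^0(\cO_F)=1$ for every fiber $F$, and
\begin{equation} \label{eqn:canonical}
K_X=f^*(K_C\otimes L^{-1})\otimes\cO_X\Bigl(\sum(m_i-1)D_i\Bigr),
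\end{equation}
where the $m_iD_i$ are the multiple fibers \cite[Theorem~2]{BM}.

\begin{proposition} \label{prop:persist}
If $f$ has no wild fiber and $H^2(X,\cO_X)\neq0$, then $\Def(f)\to\Def(X)$ is smooth.
\end{proposition}
\begin{proof}
The group $H^2(X,\cO_X)=H^1(C,L)$ is dual to $H^0(C,K_C\otimes L^{-1})$. Hence either $T_C\otimes L$ has negative degree, in which case $\omega=0$, or $T_C\otimes L$ is trivial. Assume the latter. Since $K_X$ is not trivial, \eqref{eqn:canonical} shows that there is a multiple fiber $F=mD$, with $m\geq2$, over some point $b$. It suffices to show that $\omega$ vanishes at $b$.

We first show that $D$ deforms with $X$. We have $h^0(\cO_D)=1$, and a line bundle on $D$ of degree zero on every component is trivial if it has a nonzero section~\cite{Mum}. Moreover $\chi(\cO_{jD})=0$ for all $j\geq1$. If $\cO_D(D)$ were trivial, the sequence
\[
0\to\cO_D(-D)\to\cO_{2D}\to\cO_D\to0
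\]
would give $h^1(\cO_{2D})=h^0(\cO_{2D})=2$. This is impossible, as $H^1(\cO_{2D})$ is a quotient of the one dimensional space $H^1(\cO_F)$. Therefore $\cO_D(D)$ has no sections. Its Euler characteristic is zero, so $H^1(D,\cO_D(D))=0$ as well. It follows that $D$ extends to a relative Cartier divisor $D_{A'}$ in $X_{A'}$.

Next, every flat deformation of $F$ inside $X_A$ is a fiber of $f_A$. Indeed, the relative tangent space of the Hilbert functor at $F$ is $H^0(F,\cO_F)=k$, so the functor is pro-represented there by a quotient $H$ of $A[[u]]$. The family of fibers gives a homomorphism $H\to\widehat\cO_{C_A,b}\simeq A[[z]]$ that is bijective on relative tangent spaces. The composite $A[[u]]\to A[[z]]$ is then an isomorphism, and hence so is $H\to A[[z]]$.

Thus $mD_A=f_A^{-1}(b_A)$ for a section $b_A$ of $C_A$, and this divisor extends to $mD_{A'}$. Extend $b_A$ to $C_{A'}$. Its preimages under the local extensions of $f_A$ are local extensions of the divisor. Their differences represent the restriction of $\omega$ to
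\[
H^1(F,f^*T_C|_F)=(T_C\otimes L)\otimes k(b).
\]
So $\omega(b)$ is the obstruction to extending $mD_A$ to $X_{A'}$, and it is zero.
\end{proof}

\subsection{Effective cases}

\begin{lemma}[cf.\ \cite{EHS,Lie}] \label{lem:picard}
Let $\Lambda$ be an excellent local ring with residue field $k_0$. Let $X$ be a smooth projective variety over $k_0$ with $h^2(\cO_X)=h^1(\cO_X)-q$. Then the hull $R$ of $\Def(X)$ is algebraic.
\end{lemma}
\begin{proof}
Put $a=h^1(\cO_X)$ and $b=h^2(\cO_X)$, and fix an ample line bundle $N$. The functor of extensions of $N$ to the versal deformation, on artinian $R$-algebras, has tangent space $H^1(\cO_X)$ and obstructions in $H^2(\cO_X)$. It is therefore pro-represented by a ring
\[
R[[y_1,\dots,y_a]]/(g_1,\dots,g_b).
\]
Modulo $\fm_R$, this ring is the completed local ring of $\Pic_X$ at $N$, which has dimension $q=a-b$. Choose $h_1,\dots,h_q$ so that the $g_i$ and $h_j$ together reduce to a system of parameters of $k_0[[y]]$. This is a regular sequence, so $R'=R[[y]]/(g,h)$ is finite and faithfully flat over $R$.

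The formal deformation over $R'$ carries an extension of $N$, so it is the completion of a projective $R'$-scheme. The two pullbacks of this scheme to $R'\otimes_RR'$ have the same completion. By the existence theorem the identification of the completions is algebraic, and it satisfies the cocycle condition. Such descent data are effective for algebraic spaces \cite[Tag 0ADV]{SP}. We obtain a smooth proper algebraic space over $R$ inducing the versal deformation, and Corollary~\ref{cor:effective} applies.
\end{proof}

For a surface, the hypothesis of the lemma is equivalent to $\chi(\cO_X)=1-q$.

\subsection{The main result}

\begin{lemma} \label{lem:blowup}
Let $\pi:X'\to X$ be the blow-up of a smooth projective surface over $k$ at a point $x$. Then $R_{X'}$ is defined over $\bZ$ if and only if $R_X$ is.
\end{lemma}
\begin{proof}
Consider the deformations of $X$ together with a section through $x$. They are smooth over $\Def(X)$, since $X$ is smooth. Their tangent and obstruction spaces are $H^1$ and $H^2$ of $\fm_xT_X$. Blowing up the section defines a morphism to $\Def(X')$. It is bijective on tangent and obstruction spaces, because $R\pi_*T_{X'}=\fm_xT_X$, and so it is smooth. The hull of the pointed problem is therefore a power series ring over both $R_X$ and $R_{X'}$.
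\end{proof}

\begin{proposition} \label{prop:main}
Let $X$ be a smooth projective surface over $k$. If $X$ has Kodaira dimension one, assume either that the genus one fibration of its minimal model has no wild fiber, or that $\chi(\cO_X)=1-q$. Then $R_X$ is algebraic and is defined over $\bZ$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:variables} it suffices to show that $R_X$ is defined over $\bZ$. By Lemma~\ref{lem:blowup} we may assume that $X$ is minimal. We go through the classification of surfaces~\cite{Mum,BM}.

If $\chi(\cO_X)=1-q$, apply Lemma~\ref{lem:picard} over a finitely generated field of definition, and then Proposition~\ref{prop:Z}. This covers every surface with $H^2(X,\cO_X)=0$, since the Picard scheme of such a surface is smooth. In particular it covers Kodaira dimension $-\infty$. It also covers Enriques surfaces, for which $(\chi,q)=(1,0)$, and hyperelliptic and quasi-hyperelliptic surfaces, for which $(\chi,q)=(0,1)$.

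The remaining surfaces of Kodaira dimension zero are K3 surfaces and abelian surfaces. Their hulls are power series rings over $W$ \cite{Del,Oort}.

Minimal surfaces of general type form an algebraic stack, families being taken to be algebraic spaces (\cite[Example~5.5]{Art2}; see also~\cite{Art3}). Their formal deformations are therefore effective, and Corollary~\ref{cor:effective} and Proposition~\ref{prop:Z} apply.

Finally, suppose that $X$ has Kodaira dimension one, that $H^2(X,\cO_X)\neq0$, and that the fibration $f$ has no wild fiber. By Proposition~\ref{prop:persist}, $R_f$ is a power series ring over $R_X$. By Corollary~\ref{cor:fibration}, $R_f$ is defined over $\bZ$. Hence so is $R_X$.
\end{proof}

\section{Examples} \label{sec:ex}

\subsection{Surfaces with reduced Picard scheme}

\begin{corollary}
Let $X$ be a smooth projective surface over $k$ with reduced Picard scheme and $\chi(\cO_X)\neq0$. Then $R_X$ is defined over $\bZ$. In particular, this holds if $H^1(X,\cO_X)=0$.
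\end{corollary}
\begin{proof}
We may assume that $X$ is minimal of Kodaira dimension one, with fibration $f:X\to C$. If every fiber were a multiple of a smooth curve of genus one, the topological Euler characteristic would vanish, and so would $\chi(\cO_X)$ by Noether's formula. Hence some fiber has only rational components. The Albanese morphism contracts that fiber, so it contracts all fibers, and $q=h^1(\cO_C)$. Since $h^1(\cO_X)=q$, the Leray spectral sequence gives $H^0(C,R^1f_*\cO_X)=0$. There is therefore no wild fiber.
\end{proof}

\subsection{Higher dimensions}

Let $X_1,\dots,X_d$ be smooth elliptic surfaces with sections over a curve $C$ of genus $g$. Assume that their singular fibers lie over disjoint sets, and that $\chi(\cO_{X_i})>\max(0,2-2g)$ for each $i$. Their fiber product $f:X\to C$ is a smooth variety of dimension $d+1$. By the K\"unneth formula,
\[
R^1f_*\cO_X=\bigoplus_iL_i,\qquad R^2f_*\cO_X=\bigoplus_{i<j}L_i\otimes L_j,
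\]
where $\deg L_i=-\chi(\cO_{X_i})$. Corollary~\ref{cor:higher} shows that $R_X$ is defined over $\bZ$, although $H^2(X,\cO_X)\neq0$. The same is true after any sequence of blow-ups along smooth centers contained in fibers, since these do not change the sheaves $R^if_*\cO_X$.

\subsection{Wild fibers}

Suppose that $X$ is minimal of Kodaira dimension one, that $f$ has a wild fiber, and that $\chi(\cO_X)\neq1-q$. Corollary~\ref{cor:fibration} still shows that $R_f$ is defined over $\bZ$. However, the torsion in $R^1f_*\cO_X$ makes $H^0(C,T_C\otimes R^1f_*\cO_X)$ nonzero, and our argument no longer shows that $\omega$ vanishes. The conclusion of the theorem holds for such a surface whenever $\Def(f)\to\Def(X)$ is smooth. We do not know whether it holds in general.

\end{document}
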